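\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,theorem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}[1]{\begin{trivlist}\item[]{\em Proof of #1:}}{\hfill$\Box$\end{trivlist}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}

\title{The Friedland-Hayman inequality and the geometry of convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} \
The Friedland-Hayman inequality for convex cones states that two disjointly supported, homogeneous harmonic functions with Neumann conditions on the cone have degrees satisfying $\alpha_++\alpha_-\ge2$. Beck and Jerison characterized the case of equality. We find the optimal lower bound for every dimension and every aperture of the cone, and we prove the stronger inequality $\sqrt{\alpha_+}+\sqrt{\alpha_-}\ge2$. We then make the case of equality quantitative, with the sharp exponent and a constant independent of the cone and the dimension. Finally, we extend the inequality to convex domains that are not cones. As a result, minimizers of the two-phase free boundary problem are Lipschitz up to a convex Neumann boundary in every dimension, without the Dini condition of Beck, Jerison, and Raynor.

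\section{Introduction}

The Friedland-Hayman inequality \cite{FH} limits how slowly two homogeneous harmonic functions with disjoint supports can grow. It is the geometric ingredient in the monotonicity formula of Alt, Caffarelli, and Friedman \cite{ACF}. In order to study free boundaries that meet a Neumann boundary, Beck, Jerison, and Raynor \cite{BJR} extended it to convex cones, and Beck and Jerison \cite{BJ} then determined when equality holds. Their results read as follows.

\begin{thm}[\cite{BJR,BJ}]\label{thm:BJ}
Let $\Ga_\pm$ be disjoint, open, connected subcones of an open convex cone $\Ga\subset\R^n$. Let $u_\pm$ be positive and harmonic in $\Ga_\pm$, homogeneous of degree $\alpha_\pm>0$, with weak Dirichlet conditions on $\Ga\cap\pa\Ga_\pm$ and weak Neumann conditions on $\pa\Ga\cap\pa\Ga_\pm$. Then $\alpha_++\alpha_-\ge2$. Equality holds only if, after a rotation,
\begin{equation}\label{eq:split}
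\Ga=\R\times\Ga',\qquad u_\pm=c_\pm x_1^\pm,\qquad c_\pm>0.
\end{equation}
\end{thm}

In this paper we improve Theorem \ref{thm:BJ} in three ways. We replace $2$ by the optimal function of the aperture of $\Ga$, we describe the pairs for which equality nearly holds, and we dispense with the assumption that the domain is a cone.

Harmonicity plays no role in the first two results. Let $n\ge2$, let $\Ga$ be an open convex cone, possibly $\R^n$, and set $W=\Ga\cap\mS^{n-1}$. The \emph{aperture} of $\Ga$ is the spherical diameter $D\in(0,\pi]$ of $W$. We call $f_\pm\in H^1(W)$ an \emph{admissible pair} if both functions are non-negative and non-zero and $f_+f_-=0$. We then define $\la_\pm,\alpha_\pm>0$, $u_\pm$ and $\Ga_\pm$ by
\[
\la_\pm=\alpha_\pm(\alpha_\pm+n-2)=\frac{\int_W|\nabla f_\pm|^2\,d\sigma}{\int_Wf_\pm^2\,d\sigma},\qquad
u_\pm(x)=|x|^{\alpha_\pm}f_\pm\Big(\frac x{|x|}\Big),\qquad \Ga_\pm=\{u_\pm>0\}.
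\]
The functions in Theorem \ref{thm:BJ}, extended by zero, are of this form. Our lower bound is the number $A_n(D)>0$ defined by
\[
A_n(D)\big(A_n(D)+n-2\big)=\La_n(D):=\inf_{g(0)=0}\frac{\int_0^{D/2}g'(\theta)^2\cos^{n-2}\theta\,d\theta}{\int_0^{D/2}g(\theta)^2\cos^{n-2}\theta\,d\theta}.
\]
One has $A_n(\pi)=1$, and $A_n$ is strictly decreasing.

\begin{thm}[Optimal Friedland-Hayman inequality for convex cones]\label{thm:main}
Let $n\ge3$ and let $\Ga\subset\R^n$ be an open convex cone of aperture $D$. Every admissible pair satisfies
\begin{equation}\label{eq:main}
\sqrt{\la_+}+\sqrt{\la_-}\ \ge\ 2\sqrt{\La_n(D)}\qquad\mbox{and}\qquad \alpha_++\alpha_-\ \ge\ 2A_n(D).
\end{equation}
For each $n$ and $D$, both constants are best possible, even in the setting of Theorem \ref{thm:BJ}. Equality holds in either inequality if and only if \eqref{eq:split} holds after a rotation. In particular, both are strict when $D<\pi$.
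\end{thm}

For $n=2$ the inequalities \eqref{eq:main} are elementary, with $A_2(D)=\pi/D$. The first inequality in \eqref{eq:main} implies the second, and it improves on Theorem \ref{thm:BJ} even when $\Ga=\R^n$. Letting the dimension tend to infinity gives the following form of it.

\begin{cor}\label{cor:sqrt}
For $n\ge2$, every admissible pair satisfies $\sqrt{\alpha_+}+\sqrt{\alpha_-}\ge2$.
\end{cor}

To state the second result, let $\gamma$ be the probability measure on $\Ga$ proportional to $e^{-|x|^2/2}dx$, and let $\|\cdot\|$ be the norm of $L^2(\gamma)$.

\begin{thm}[Stability]\label{thm:stab}
There is an absolute constant $C$ with the following property. Take an admissible pair on an open convex cone $\Ga\subset\R^n$, $n\ge2$, normalized by $\|u_\pm\|^2=1/2$, and set $\delta=\alpha_++\alpha_--2$. Then there is a unit vector $e$ such that, with $\ell(x)=e\cdot x$,
\begin{equation}\label{eq:stab}
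\|\nabla(u_+-u_-)-e\|^2+\sum_\pm\|u_\pm-\ell^\pm\|^2+\sum_\pm\gamma\big(\Ga_\pm\triangle\{\pm\ell>0\}\big)^2\le C\delta,
\end{equation}
and, for all $g\in H^1(\gamma)$,
\begin{equation}\label{eq:almostsplit}
\Big|\int(\pa_eg-\ell g)\,d\gamma\Big|\le C\sqrt\delta\,\|g\|_{H^1(\gamma)}.
\end{equation}
The power of $\delta$ in \eqref{eq:stab} cannot be increased.
\end{thm}

The integral in \eqref{eq:almostsplit} is the Gaussian flux of $ge$ through $\pa\Ga$. So \eqref{eq:almostsplit} says that $\Ga$ nearly splits off the line $\R e$.

For the third result, let $\Om\subset\R^n$ be bounded, open and convex. Fix $x_0\in\bar\Om$, and let $p_t$ be the Neumann heat kernel of $\pa_t-\Delta$ on $\Om$ with pole at $x_0$.

\begin{thm}[Friedland-Hayman inequality for convex domains]\label{thm:heat}
Let $t>0$, and let $f_\pm\in H^1(\Om)\cap C(\bar\Om)$ be non-negative and non-zero, with $f_+f_-=0$. Then
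\[
\sqrt{a_+}+\sqrt{a_-}\ge2,\qquad\mbox{where}\quad a_\pm=2t\,\frac{\int_\Om|\nabla f_\pm|^2p_t\,dx}{\int_\Om f_\pm^2\,p_t\,dx}.
\]
In particular, $a_++a_-\ge2$.
\end{thm}

On a convex cone with vertex $x_0$, the kernel $p_t$ is a Gaussian, and the quotients $a_\pm$ of $u_\pm$ equal $\alpha_\pm$. Thus Theorem \ref{thm:heat} is the counterpart of Corollary \ref{cor:sqrt} in the absence of dilation invariance. It has the following application.

\begin{thm}\label{thm:lip}
Let $\Om\subset\R^n$ be bounded, open and convex with $0\in\bar\Om$, and let $0\le Q\le1$ be measurable. Suppose that $u\in H^1(\Om\cap B_2)$ minimizes
\[
\int_{\Om\cap B_2}\big(|\nabla v|^2+Q\,1_{\{v>0\}}\big)\,dx
\]
among functions $v$ that agree with $u$ outside a compact subset of $B_2$, with no condition on $\pa\Om$. Then, with $C$ depending only on $n$,
\[
\operatorname*{ess\,sup}_{\Om\cap B_{1/2}}|\nabla u|^2\le C\Big(1+\frac1{|\Om\cap B_2|}\int_{\Om\cap B_2}|\nabla u|^2\,dx\Big).
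\]
\end{thm}

We now describe how these results relate to earlier work. The known proofs of Theorem \ref{thm:BJ} compare $\Ga$ with a fixed model, through the L\'evy-Gromov inequality \cite{BJR} or Caffarelli's contraction theorem \cite{BJ}, and so they give the constant $2$. The same is true of a comparison through the spherical contraction recently constructed by Aryan, Han, and Zhu \cite{AHZ}. For the classical inequality see also \cite{CaS,Sa}, and for metric measure cones see \cite{Lin}. The number $\La_n(D)$ is the sharp lower bound for the first non-zero Neumann eigenvalue of $W$, due to Kr\"oger \cite{Kr}, Chen and Wang \cite{CW}, and Bakry and Qian \cite{BQ}. That bound gives $\max(\la_+,\la_-)\ge\La_n(D)$, and it is the special case of \eqref{eq:main} in which $f_\pm$ are the two parts of an eigenfunction. Our reduction to one dimension is the localization method of Payne and Weinberger \cite{PW}, in the form given by Klartag \cite{Kl}. The new step is a comparison of the two phases at equal values of their Pr\"ufer angles. It uses neither rearrangement nor the original Friedland-Hayman theorem.

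For $\Ga=\R^n$, stability with the sharp exponent in $L^2$ and in measure follows from the quantitative Faber-Krahn inequality of Allen, Kriventsov, and Neumayer \cite{AKN}, with a constant depending on $n$. Fleschler, Tolsa, and Villa \cite{FTV} prove refinements of a different kind in that setting. Our proof instead builds on the stability of the Gaussian Poincar\'e inequality, as in Courtade and Fathi \cite{CF} and Herscovici, Livshyts, Rotem, and Volberg \cite{HLRV}.

Lipschitz regularity up to a convex Neumann boundary was proved by Gemmer, Moon, and Raynor \cite{GMR} for $n=2$, and in \cite{BJR} for higher dimensions under a Dini condition on $\pa\Om$. Hosle \cite{Ho} recently proposed a functional based on Green's function with the aim of removing that condition, and treated $n=2$. We use a version of Caffarelli's parabolic functional \cite{Ca}. The principle that heat kernels inherit Gaussian inequalities under non-negative curvature is due to Bakry and Ledoux \cite{BL}.

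Section \ref{sec:oneD} contains the one-dimensional inequality. In Section \ref{sec:cones} we deduce Theorem \ref{thm:main}, Corollary \ref{cor:sqrt} and Theorem \ref{thm:stab}. Theorems \ref{thm:heat} and \ref{thm:lip} are proved in Section \ref{sec:domains}. We close with some remarks and two questions.

\section{Proof of the one-dimensional inequality}\label{sec:oneD}

Fix $n\ge3$ and write $d=n-2$, $\La=\La_n$. A \emph{needle} is a bounded interval $I=(a,b)$ with a smooth positive weight $\rho$ such that $w=-\rho'/\rho$ satisfies
\begin{equation}\label{eq:needle}
w'\ge d+w^2/d.
\end{equation}
The model is $\rho=\cos^d\theta$, for which $w=d\tan\theta$. By \eqref{eq:needle}, the function $\arctan(w/d)$ has derivative at least $1$, so $b-a\le\pi$. For $-\pi/2<q\le p<\pi/2$ we have $\cos p\cos q\le\cos^2\frac{p-q}2$, and hence $\tan p-\tan q\ge2\tan\frac{p-q}2$. It follows that
\begin{equation}\label{eq:twopoint}
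w(y)-w(x)\ge2d\tan\frac{y-x}2,\qquad a<x\le y<b.
\end{equation}
For non-zero $g\in H^1(I,\rho)$, put $R(g)=\int g'^2\rho\big/\int g^2\rho$.

\begin{lem}\label{lem:prufer}
Let $s\in I$ and $\om>0$, and let $\phi$ be the solution on $[s,b)$ of
\begin{equation}\label{eq:prufer}
\phi'=\om-w\sin\phi\cos\phi,\qquad\phi(s)=0.
\end{equation}
Suppose that some non-zero $g\in H^1(I,\rho)$ vanishes on $(a,s]$ and has $R(g)<\om^2$. Then $\phi$ reaches $\pi/2$ at a first point $s_1<b$, and $\phi'>0$ on $[s,s_1]$.
\end{lem}

\begin{proof}{Lemma \ref{lem:prufer}}
Since $\phi'=\om$ wherever $\phi=0$, we have $\phi>0$ on $(s,b)$. Suppose that $\phi<\pi/2$ throughout. Then $y=\om\cot\phi$ is positive and solves $y'=wy-y^2-\om^2$, so
\begin{equation}\label{eq:picone}
(\rho yg^2)'=\rho\,\big[g'^2-\om^2g^2-(g'-yg)^2\big].
\end{equation}
As $t\downarrow s$ we have $y(t)\sim(t-s)^{-1}$ and $g(t)^2=o(t-s)$. Integrating \eqref{eq:picone} therefore gives $\int_s^t(g'^2-\om^2g^2)\rho\ge0$ for all $t<b$. This contradicts $R(g)<\om^2$, so $s_1$ exists.

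At $s$ and $s_1$ we have $\phi'=\om$. At a zero of $\phi'$ in $(s,s_1)$ we have $\phi''=-w'\sin\phi\cos\phi<0$, so every such zero is a strict local maximum. After a local maximum, $\phi$ would have to pass through a local minimum before reaching $\pi/2$. Hence $\phi'$ has no zeros.
\end{proof}

We also need some properties of $\La$. Identity \eqref{eq:picone} with $\rho=\cos^d\theta$, $y=\cot\theta$ and $\om^2=d+1$ gives $\La(\pi)\ge n-1$, and $g=\sin\theta$ gives equality. Next set $V(D)=\int_0^{D/2}\cos^d\theta\,d\theta$, and let $D'<D\le\pi$. Replacing a test function $g$ for $\La(D')$ by $\int_0^\theta|g'|$ makes it non-decreasing and does not increase its quotient. Extending it by a constant to $[0,D/2]$ then leaves the numerator unchanged and multiplies the denominator by at least $V(D)/V(D')$. Therefore
\begin{equation}\label{eq:mono}
\La(D')\ge\La(D)\,\frac{V(D)}{V(D')},\qquad 0<D'<D\le\pi.
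\end{equation}
In particular, $\La$ is strictly decreasing.

\begin{prop}\label{prop:oneD}
Let $(I,\rho)$ be a needle of length $|I|$, and let $g_\pm\in H^1(I,\rho)$ be non-zero with $g_+g_-=0$. Then
\[
\sqrt{R(g_+)}+\sqrt{R(g_-)}\ge2\sqrt{\La(|I|)}.
\]
The inequality is strict if $|I|<\pi$ and $\rho$ tends to zero at an endpoint of $I$.
\end{prop}

\begin{proof}{Proposition \ref{prop:oneD}}
The quotient $R(g_\pm)$ is a weighted average of the quotients of the restrictions of $g_\pm$ to the components of $\{g_\pm\ne0\}$. So we may assume that each of these two sets is an interval. After relabelling, there is $s\in I$ such that $g_+=0$ on $(a,s]$ and $g_-=0$ on $[s,b)$.

Fix $\om_\pm>\sqrt{R(g_\pm)}$. Apply Lemma \ref{lem:prufer} to $g_+$, and to $g_-$ on the reflected needle, and take the angle $\phi$ as the independent variable. This gives smooth increasing functions $t_\pm$ on $[0,\pi/2]$ with $t_\pm(0)=0$, $s\pm t_\pm\in I$, and
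\[
\frac1{t_\pm'(\phi)}=\om_\pm\mp w\big(s\pm t_\pm(\phi)\big)\sin\phi\cos\phi>0.
\]
Set $m=(t_++t_-)/2$ and $\om=(\om_++\om_-)/2$. Then $1/m'$ is the harmonic mean of $1/t_+'$ and $1/t_-'$, so it is at most their arithmetic mean. By \eqref{eq:twopoint},
\[
\frac1{m'}\le\om-\frac{w(s+t_+)-w(s-t_-)}2\,\sin\phi\cos\phi\le\om-d\tan m\,\sin\phi\cos\phi.
\]
Thus the inverse function of $m$ is a subsolution of \eqref{eq:prufer} for the model needle, starting at $0$. It reaches $\pi/2$ at the point $m_1=m(\pi/2)<|I|/2$.

Now let $g$ solve $g''-d\tan\theta\,g'+\om^2g=0$ with $g(0)=0$ and $g'(0)=1$. The polar angle $\phi_0$ of the vector $(g',\om g)$ solves $\phi_0'=\om-d\tan\theta\sin\phi_0\cos\phi_0$ with $\phi_0(0)=0$. By the comparison principle, $\phi_0$ reaches $\pi/2$ at some $m_0\le m_1$. Then $g'(m_0)=0$, and integration by parts shows that $g$ has quotient $\om^2$ on $[0,m_0]$. Hence $\om^2\ge\La(2m_0)\ge\La(|I|)$. Letting $\om_\pm\downarrow\sqrt{R(g_\pm)}$ proves the inequality.

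For the last assertion, return to the original $g_\pm$ and suppose that $\rho\to0$ at $a$. Being log-concave, $\rho$ is increasing near $a$. For $a<t<t_0$ with $t_0$ near $a$, we therefore have
\[
|g_\pm(t)|\sqrt{\rho(t)}\le|g_\pm(t_0)|\sqrt{\rho(t)}+\sqrt{t_0-a}\ \|g_\pm'\|_{L^2(\rho)}.
\]
Letting $t\to a$ and then $t_0\to a$ shows that $g_\pm^2\rho\to0$ at $a$. So restriction to $(a+\eta,b)$ increases the positive numbers $R(g_\pm)$ by at most $o(\eta)$. On the other hand, if $|I|<\pi$, then \eqref{eq:mono} gives $\La(|I|-\eta)\ge\La(|I|)+c\eta$ with $c>0$. The inequality on $(a+\eta,b)$, for small $\eta$, thus implies strict inequality on $I$.
\end{proof}

\section{Consequences for convex cones}\label{sec:cones}

\subsection{The optimal inequality}

The set $W$ is a geodesically convex manifold of dimension $n-1$ with Ricci curvature $n-2$. In this case Klartag's localization theorem takes the following form.

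\begin{thm}[Klartag, Theorems 1.4 and 1.5 in \cite{Kl}]\label{thm:Kl}
Let $n\ge3$, and let $F\in L^1(W)$ have integral zero. There are a $1$-Lipschitz function $U$ on $W$, a measurable set $S\subset W$ outside which $F=0$ almost everywhere, a partition of $S$ into minimizing geodesic arcs $I$, and a disintegration $\sigma|_S=\int\sigma_I\,d\nu(I)$, such that for $\nu$-almost every $I$:

\emph{(i)} $U$ increases with unit speed along $I$;

\emph{(ii)} $\sigma_I$ is carried by $I$, and its density $\rho_I$ with respect to arclength makes $I$ a needle;

\emph{(iii)} $\int F\,d\sigma_I=0$.
\end{thm}

\begin{proof}{Theorem \ref{thm:main}, except for equality when $D=\pi$}
\emph{The inequalities.} Put $\om_\pm=\sqrt{\la_\pm}$ and normalize so that $\om_\pm\int f_\pm^2\,d\sigma=1$. Apply Theorem \ref{thm:Kl} to $F=\om_+f_+^2-\om_-f_-^2$. Since $f_+f_-=0$, both functions vanish almost everywhere outside $S$. Hence
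\[
m_I:=\om_+\int f_+^2\,d\sigma_I=\om_-\int f_-^2\,d\sigma_I
\]
defines a probability measure $dP=m_I\,d\nu$ on the set of arcs.

Choose smooth functions converging to $f_\pm$ in $H^1(W)$ with square-summable errors. By the disintegration, they and their gradients converge in $L^2(\sigma_I)$ for almost every $I$. So for almost every $I$, the restrictions of $f_\pm$ belong to $H^1(I,\rho_I)$, have derivatives bounded by $|\nabla f_\pm|$, and have product zero. For $m_I>0$ define $r_\pm(I)\ge0$ by $r_\pm(I)^2=\int|\nabla f_\pm|^2d\sigma_I\big/\int f_\pm^2\,d\sigma_I$. Then $\int r_\pm^2\,dP\le\om_\pm\int|\nabla f_\pm|^2d\sigma=\om_\pm^2$. The Cauchy-Schwarz inequality and Proposition \ref{prop:oneD} give
\begin{equation}\label{eq:chain}
\om_++\om_-\ge\int(r_++r_-)\,dP\ge2\int\sqrt{\La(|I|)}\,dP\ge2\sqrt{\La(D)}.
\end{equation}
This is the first inequality in \eqref{eq:main}. The second follows because $\alpha=\sqrt{\om^2+d^2/4}-d/2$ is a convex, strictly increasing function of $\om>0$. For the same reason, equality in the second forces equality in the first.

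\emph{Strictness when $D<\pi$.} Suppose that equality holds throughout \eqref{eq:chain}. By \eqref{eq:mono} and Proposition \ref{prop:oneD}, there is a family $\mathcal G$ of arcs, of full $P$-measure, on which $|I|=D$ and $\rho_I$ has positive limits at both ends. Extend $U$ continuously to $\bar W$, and let $a_I,b_I$ be the initial and final points of $I\in\mathcal G$. We have $U(b_I)-U(a_I)=D$, while the oscillation of $U$ is at most $D$. So $U$ attains its minimum at every $a_I$ and its maximum at every $b_I$. It follows that $\operatorname{dist}(a_I,b_J)=D$, that is, $a_I\cdot b_J=\cos D$, for all $I,J\in\mathcal G$.

The affine hulls of $\{a_I\}$ and $\{b_I\}$ therefore have orthogonal directions. One of them, say the first, has dimension at most $\lfloor n/2\rfloor\le n-2$. It meets $\mS^{n-1}$ in a point or a sphere of codimension at least two, whose $\eta$-neighborhood $N_\eta$ has $\sigma(N_\eta)=O(\eta^2)$. But $\liminf_{\eta\to0}\sigma_I(N_\eta)/\eta>0$ for each $I\in\mathcal G$. This contradicts Fatou's lemma.

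\emph{Sharpness.} For $D=\pi$ the configuration \eqref{eq:split} gives equality. For $D<\pi$, consider the convex cones
\[
\Ga^\eta=\{(x_1,x_2,x')\in\R\times\R\times\R^{n-2}:\ |x_1|<x_2\tan L,\ \ |x'|<\eta x_2\}.
\]
The aperture of $\Ga^\eta$ is continuous in $L$ and lies between $2L$ and $2L+2\eta$. So it equals $D$ for some $L\in[D/2-\eta,D/2]$. Write $x=(\sin\theta,\xi\cos\theta)$ with $\xi\in\mS^{n-2}$, so that $d\sigma=\cos^d\theta\,d\theta\,d\xi$. The cross-section of $\Ga^\eta$ is given by $|\theta|<L_\eta(\xi)$, with $\xi$ in a small cap, and $L_\eta(\xi)$ tends to $D/2$ from below, uniformly as $\eta\to0$. Let $g$ be the minimizer for $\La(D)$. The test functions $g(\pm\theta)$ show that the first mixed eigenvalues of the two halves $\Ga^\eta\cap\{\pm x_1>0\}$ are at most $\La(D)+o(1)$. Hence neither constant can be increased.
\end{proof}

\begin{proof}{Corollary \ref{cor:sqrt}}
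If $u=|x|^\alpha f(x/|x|)$ with $\alpha>0$, and $f$ has Rayleigh quotient $\la$ on $W$, then polar coordinates give $\|\nabla u\|^2/\|u\|^2=(\alpha^2+\la)/(2\alpha+n-2)$. This equals $\alpha$ exactly when $\la=\alpha(\alpha+n-2)$. In particular,
\begin{equation}\label{eq:gauss}
\|\nabla u_\pm\|^2=\alpha_\pm\|u_\pm\|^2.
\end{equation}
As in \cite{BJ}, regard $u_\pm$ as functions on $\Ga\times\R^N$. Their degrees and Gaussian quotients are unchanged, so they come from an admissible pair with the same $\alpha_\pm$. By \eqref{eq:main},
\[
\sum_\pm\sqrt{\alpha_\pm(\alpha_\pm+n+N-2)}\ge2\sqrt{n+N-1}.
\]
Divide by $\sqrt N$ and let $N\to\infty$.
\end{proof}

\subsection{Stability and the case of equality}

In this subsection all integrals are taken with respect to $\gamma$, and $C$ denotes an absolute constant. Convexity of $\Ga$ gives two standard facts. The first is the Poincar\'e inequality $\|g-\int g\|\le\|\nabla g\|$ of Brascamp and Lieb \cite{BrL}. The second is that for $h\in L^2(\gamma)$ with $\int h=0$ there is $\psi\in H^2(\gamma)$ such that
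\begin{equation}\label{eq:bochner}
\int\nabla\psi\cdot\nabla g=\int hg\quad\mbox{for all }g\in H^1(\gamma),\qquad\|D^2\psi\|^2+\|\nabla\psi\|^2\le\|h\|^2.
\end{equation}
On a smooth, bounded, convex domain, \eqref{eq:bochner} is the integrated Bochner formula for the Neumann problem $x\cdot\nabla\psi-\Delta\psi=h$, the boundary term having a favorable sign. For $\Ga$, exhaust by such domains, subtract the mean of $h$ on each, and take weak limits.

\begin{lem}\label{lem:poinc}
Let $h\in H^1(\gamma)$ satisfy $\int h=0$, $\|h\|=1$ and $\|\nabla h\|^2=1+\eps$, and let $\psi$ be as in \eqref{eq:bochner}. Then there is $p\in\R^n$ with $\int p\cdot x=0$ such that
\[
\|\nabla h-p\|+\|\nabla\psi-p\|+\Big|\int h|h|\Big|\le C\sqrt\eps.
\]
\end{lem}

\begin{proof}{Lemma \ref{lem:poinc}}
Expanding the square and using \eqref{eq:bochner}, we find that for any mean-zero $h\in H^1(\gamma)$,
\begin{equation}\label{eq:deficit}
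\|\nabla h-\nabla\psi\|^2+\|D^2\psi\|^2\le\|\nabla h\|^2-\|h\|^2.
\end{equation}
In our case the right side is $\eps$. With $q=\int\nabla\psi$, the Poincar\'e inequality gives $\|\nabla\psi-q\|\le\sqrt\eps$.

We claim that $q$ is almost orthogonal to the barycenter $\bar x=\int x$. Let $\psi_i$ be the solution of \eqref{eq:bochner} for $x_i-\bar x_i$. Because $\Ga$ is a cone, $\int|x|^2=n$. Applying \eqref{eq:deficit} to each $x_i-\bar x_i$ and summing gives
\[
\sum_i\|e_i-\nabla\psi_i\|^2\le n-\int|x-\bar x|^2=|\bar x|^2.
\]
Also $\int x\cdot\nabla\psi=\int\Delta\psi$, since $x\cdot\nabla\psi-\Delta\psi=h$ has mean zero. Hence
\[
\bar x\cdot q=\int\Delta\psi-\sum_i\int(x_i-\bar x_i)\,\pa_i\psi=\sum_i\int(e_i-\nabla\psi_i)\cdot\nabla\pa_i\psi,
\]
and so $|\bar x\cdot q|\le|\bar x|\,\|D^2\psi\|\le|\bar x|\sqrt\eps$. The orthogonal projection $p$ of $q$ onto $\bar x^\perp$ thus satisfies $|p-q|\le\sqrt\eps$. This proves the first two bounds.

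For the third we use Stein's method, as in \cite{CF}. Since $|q|\le\|\nabla\psi\|\le1$, the function
\[
\nabla\psi\cdot\nabla h-|q|^2=\nabla\psi\cdot(\nabla h-\nabla\psi)+(\nabla\psi-q)\cdot(\nabla\psi+q)
\]
has $L^1(\gamma)$ norm at most $3\sqrt\eps$. As $\int\nabla\psi\cdot\nabla h=1$, it follows that $\int|1-\nabla\psi\cdot\nabla h|\le6\sqrt\eps$. Set $M(t)=e^{t^2/2}\int_t^\infty e^{-s^2/2}ds$ and $F(t)=-|t|-M(|t|)$. Then $F'(t)=-tM(|t|)$, so $|F'|\le1$ and $F'(t)-tF(t)=t|t|$. Taking $g=F(h)$ in \eqref{eq:bochner}, we obtain
\[
\Big|\int h|h|\Big|=\Big|\int F'(h)\,(1-\nabla\psi\cdot\nabla h)\Big|\le6\sqrt\eps.
\]
\end{proof}

\begin{proof}{Theorem \ref{thm:stab}}
Suppose first that $\delta\le1$. By Corollary \ref{cor:sqrt},
\[
(\sqrt{\alpha_+}-\sqrt{\alpha_-})^2=2(2+\delta)-(\sqrt{\alpha_+}+\sqrt{\alpha_-})^2\le2\delta,
\]
and hence $(\alpha_+-\alpha_-)^2\le12\delta$. Choose $c_\pm>0$ so that $h=c_+u_+-c_-u_-$ has mean zero and norm one. With $\kappa=\int h|h|$ we have $c_\pm^2=1\pm\kappa$. By \eqref{eq:gauss} and Lemma \ref{lem:poinc},
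\[
\eps:=\|\nabla h\|^2-1=\frac\delta2+\frac\kappa2(\alpha_+-\alpha_-)\le\frac\delta2+C\sqrt{\eps\delta}.
\]
Therefore
\begin{equation}\label{eq:epsdelta}
\eps\le C\delta,\qquad|c_\pm-1|\le|\kappa|\le C\sqrt\delta.
\end{equation}

If $\delta$ exceeds a small absolute constant, then \eqref{eq:stab} and \eqref{eq:almostsplit} hold trivially for any unit vector $e\perp\bar x$, because then $\|\ell\|\le1$. So assume that $\delta$ is small. The vector $p$ of Lemma \ref{lem:poinc} satisfies $\big||p|-1\big|\le C\sqrt\delta$, and we take $e=p/|p|$. Write $u=u_+-u_-$. Since $h-\ell$ has mean zero, Lemma \ref{lem:poinc}, \eqref{eq:epsdelta} and the Poincar\'e inequality give
\[
\|h-\ell\|_{H^1(\gamma)}+\|u-\ell\|_{H^1(\gamma)}+\|\nabla\psi-e\|\le C\sqrt\delta.
\]
As $|u_\pm-\ell^\pm|\le|u-\ell|$, this bounds the first two terms in \eqref{eq:stab}. It also proves \eqref{eq:almostsplit}, because
\[
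\int(\pa_eg-\ell g)=\int(e-\nabla\psi)\cdot\nabla g+\int(h-\ell)g.
\]

To estimate $B=\Ga_+\triangle\{\ell>0\}$, consider $k=|u_+-\ell^+|$. On $B$ it equals either $\ell$ or $u$. Off $B$ it equals either $|u-\ell|$ or $0$. Thus $\pa_ek\ge1_B-|\nabla u-e|$ almost everywhere. Since $\|k\|\le C\sqrt\delta$ and $\|\nabla k\|\le C$, \eqref{eq:almostsplit} yields
\[
\gamma(B)\le\int\pa_ek+\|\nabla u-e\|\le\int\ell k+C\sqrt\delta\le C\sqrt\delta.
\]
The same argument applies to $\Ga_-$.

Finally, let $\Ga=\R^n$, and let $\Ga_\pm$ be complementary wedges of opening $\pi\pm t$. Then $\delta=2t^2/(\pi^2-t^2)$, while $\gamma(\Ga_+)$ exceeds the measure of every half-space through the origin by $t/2\pi$. So the power of $\delta$ is sharp.
\end{proof}

\begin{proof}{Theorem \ref{thm:main}, equality when $D=\pi$}
Suppose that $\sqrt{\la_+}+\sqrt{\la_-}=2\sqrt{n-1}$. The function $G(s)=s\sqrt{s^2+d}$ is increasing and strictly convex for $s>0$, and our assumption says that $G(\sqrt{\alpha_+})+G(\sqrt{\alpha_-})=2G(1)$. Corollary \ref{cor:sqrt} then forces $\alpha_\pm=1$, so $\delta=0$. By \eqref{eq:stab}, $u_\pm$ is a multiple of $\ell^\pm$. By \eqref{eq:almostsplit}, $\pa_e1_\Ga=0$ as a distribution on $\R^n$, so $\Ga+\R e=\Ga$. This is \eqref{eq:split}.
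\end{proof}

\section{Consequences for convex domains}\label{sec:domains}

\subsection{The inequality for the heat kernel}

The proof in \cite{BJ} realizes $\gamma$ as a contracted image of a Gaussian measure. We do the same for the heat kernel, using a Gaussian measure in many more variables.

\begin{proof}{Theorem \ref{thm:heat}}
First let $g_\pm$ be non-zero, bounded Lipschitz functions on $\R^m$ with $g_+g_-=0$. Apply \eqref{eq:main} on $\mS^{N-1}$ to $|g_\pm|(\sqrt Ny_1,\dots,\sqrt Ny_m)$. As $N\to\infty$, the law of $\sqrt N(y_1,\dots,y_m)$ converges in total variation to the standard Gaussian measure $\gamma_m$. Hence
\begin{equation}\label{eq:gaussFH}
\sum_\pm\frac{\|\nabla g_\pm\|_{L^2(\gamma_m)}}{\|g_\pm\|_{L^2(\gamma_m)}}\ge2.
\end{equation}

Let $\Pi$ be the nearest point projection onto $\bar\Om$. For $\xi=(\xi_1,\dots,\xi_k)\in\R^{nk}$, define
\[
X_0=x_0,\qquad X_j=\Pi\big(X_{j-1}+\sqrt{2t/k}\ \xi_j\big),\qquad T_k(\xi)=X_k.
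\]
Since $\Om$ is convex, $\Pi$ is $1$-Lipschitz, and so
\[
|T_k(\xi)-T_k(\xi')|\le\sqrt{2t/k}\,\sum_j|\xi_j-\xi_j'|\le\sqrt{2t}\,|\xi-\xi'|.
\]
This recursion is the projection scheme for reflecting Brownian motion. On a bounded convex domain it converges in law to that process \cite{Ta,Sl}, whose transition density is the Neumann heat kernel \cite{BH}. That is, the image of $\gamma_{nk}$ under $T_k$ converges weakly to $p_t\,dx$.

If $f_\pm\in C^1(\R^n)$ have product zero, apply \eqref{eq:gaussFH} to $g_\pm=f_\pm\circ T_k$. Since $|\nabla g_\pm|\le\sqrt{2t}\,|\nabla f_\pm|\circ T_k$, the theorem follows on letting $k\to\infty$. In general, the functions $(f_\pm-\eta)^+$ have disjoint compact supports in $\bar\Om$, so they are limits in $H^1(\Om)$ of smooth functions with disjoint supports. They tend to $f_\pm$ in $H^1(\Om)$ as $\eta\to0$, and $p_t$ is bounded. This completes the proof.
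\end{proof}

\subsection{The Alt-Caffarelli-Friedman estimate}

From now on, $c$ and $C$ depend only on $n$. For $x_0\in\bar\Om$ write
\[
\Om_r=\Om\cap B_r(x_0),\qquad\|g\|_r^2=\frac1{|\Om_r|}\int_{\Om_r}|g|^2\,dx.
\]
Convexity gives the doubling property $|\Om_{\theta r}|\ge\theta^n|\Om_r|$ for $0<\theta\le1$. Moreover, $\bar\Om$ is an $\mathrm{RCD}(0,n)$ space whose heat flow is the Neumann one. So by Jiang, Li, and Zhang \cite{JLZ},
\begin{equation}\label{eq:kernel}
p_t(x)\ge\frac{c}{|\Om_{\sqrt t}|}\,e^{-C|x-x_0|^2/t},\qquad p_t(x)+\sqrt t\,|\nabla p_t(x)|\le\frac C{|\Om_{\sqrt t}|}\,e^{-c|x-x_0|^2/t}.
\end{equation}
We say that $u$ is \emph{subharmonic} in $\Om_R$ if $\int_\Om\nabla u\cdot\nabla\zeta\le0$ for all non-negative $\zeta\in H^1(\Om)$ vanishing outside a compact subset of $B_R(x_0)$. It is \emph{harmonic} if equality always holds. These notions include the Neumann condition on $\pa\Om$.

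\begin{prop}\label{prop:ACF}
Let $u_\pm\in H^1(\Om_R)$ be non-negative, subharmonic, and continuous on $\bar\Om\cap B_R(x_0)$, with $u_+u_-=0$. Then for $0<r\le R/2$,
\[
\prod_\pm\|\nabla u_\pm\|_r^2+\frac1{r^4}\prod_\pm\int_{\Om_r}\frac{|\nabla u_\pm|^2}{|x-x_0|^{n-2}}\,dx\le\frac C{R^4}\prod_\pm\|u_\pm\|_R^2.
\]
\end{prop}

\begin{proof}{Proposition \ref{prop:ACF}}
Take $x_0=0$ and $R=1$. Let $\chi$ be a smooth cut-off function, equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$. We may assume that $v_\pm=\chi u_\pm$ are both non-zero. Dropping the sign from the notation, set
\[
M=\|u\|_1^2,\qquad H(t)=\int_\Om v^2p_t,\qquad G(t)=\int_\Om|\nabla v|^2p_t.
\]
Then $H'=-\int_\Om\nabla(v^2)\cdot\nabla p_t$. Subharmonicity with $\zeta=\chi^2up_t$ gives, for $0<t\le1$,
\[
G\le\tfrac12H'+\int_\Om u^2\big(|\nabla\chi|^2p_t+\chi\nabla\chi\cdot\nabla p_t\big)\le\tfrac12H'+3C_1Mt^2.
\]
Here $C_1$ depends only on $n$, by \eqref{eq:kernel} and doubling, since $\nabla\chi=0$ on $B_{1/2}$. Integrating and using $H\ge0$, we get
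\begin{equation}\label{eq:EH}
E(t):=\int_0^tG(s)\,ds+2C_1Mt^3\le\tfrac12H(t)+3C_1Mt^3.
\end{equation}
Put $\mu=\min(G/H,1/t)$. By \eqref{eq:EH},
\[
E'\ge\mu H+6C_1Mt^2\ge2\mu\,(E-3C_1Mt^3)+6C_1Mt^2\ge2\mu E.
\]
Theorem \ref{thm:heat} gives $\mu_++\mu_-\ge1/t$. Therefore $t^{-2}E_+(t)E_-(t)$ is non-decreasing on $(0,1]$. Since $E(1)\le CM$ by \eqref{eq:EH} and \eqref{eq:kernel}, we conclude that $E_+(r^2)E_-(r^2)\le Cr^4M_+M_-$.

It remains to note that for $x\in\Om_r$,
\[
\int_0^{r^2}p_t(x)\,dt\ge c\,\max\big(r^2/|\Om_r|,\ |x|^{2-n}\big).
\]
This follows by integrating the lower bound in \eqref{eq:kernel} over $[r^2/2,r^2]$ and over $[|x|^2/2,|x|^2]$.
\end{proof}

\subsection{Lipschitz regularity}

The passage from Proposition \ref{prop:ACF} to a Lipschitz bound adapts the interior arguments of \cite{ACF,DT}. We use the Poincar\'e inequality on the convex sets $\Om_r$ \cite{PW}, and the following estimates for a harmonic function $h$ in $\Om_r$:
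\begin{equation}\label{eq:harm}
\sup_{\Om_{r/2}}|\nabla h|\le C\|\nabla h\|_r,\qquad\sup_{\Om_{r/2}}h^-\le C\|h^-\|_r,\qquad\sup_{\Om_{r/2}}|\nabla h|\le\frac Cr\inf_{\Om_{r/2}}h\ \ \mbox{if }h\ge0.
\end{equation}
The second is Moser's estimate, which needs only doubling and the Poincar\'e inequality. The other two are the gradient estimates of Jiang \cite{Ji}, which apply to $\mathrm{RCD}(0,n)$ spaces.

\begin{proof}{Theorem \ref{thm:lip}}
\emph{Continuity.} Let $x_0\in\bar\Om$ and $\bar B_r(x_0)\subset B_2$, and put $N(r)=\|\nabla u\|_r$. Let $h$ minimize the Dirichlet integral among functions equal to $u$ outside $B_r(x_0)$. Then $h$ is harmonic in $\Om_r$ and $\|\nabla h\|_r\le N(r)$. Minimality of $u$ gives
\begin{equation}\label{eq:replace}
\|\nabla(u-h)\|_r^2=N(r)^2-\|\nabla h\|_r^2\le1.
\end{equation}
By \eqref{eq:harm} and doubling, $N(\theta r)\le CN(r)+\theta^{-n/2}$ for $\theta\le1/2$. Iterating with a fixed small $\theta$ yields $N(s)\le C(r/s)^{1/2}(N(r)+1)$ for $s\le r$. Summing the Poincar\'e inequality over dyadic scales, we find that $u$ is locally H\"older continuous on $\bar\Om\cap B_2$ and
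\begin{equation}\label{eq:holder}
\|u-u(x_0)\|_s\le C\sqrt{sr}\,\big(N(r)+1\big),\qquad s\le r.
\end{equation}
In particular, $u$ is harmonic near each point of $\bar\Om\cap B_2$ at which $u\ne0$. Testing with $\zeta\min\big((\pm u-\eta)^+/\eta,1\big)$ and letting $\eta\to0$ shows that $u^\pm$ are subharmonic.

\emph{The bound at zeros.} Let $x_0\in\bar\Om\cap B_{3/4}$ with $u(x_0)=0$, and set $K=N(1)+1$. By \eqref{eq:holder}, $\|u\|_1\le CK$. Fix $r\le1$. Proposition \ref{prop:ACF} shows that one of $\|\nabla u^\pm\|_{r/2}$ is at most $CK$. We treat the case of $u^-$; in the other case, replace $u$ and $h$ by $-u$ and $-h$ in what follows.

By \eqref{eq:replace}, $\|\nabla(u^+-h)\|_{r/2}\le CK$. After adding a constant to $h$, we have $\|u^+-h\|_{r/2}\le CrK$, and hence $\|h^-\|_{r/2}\le CrK$. By \eqref{eq:harm}, $h+CrK\ge0$ on $\Om_{r/4}$. Apply the last estimate in \eqref{eq:harm} to this function, and then use \eqref{eq:holder}. For any $\theta\le1/8$ we get
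\[
\sup_{\Om_{r/8}}|\nabla h|\le\frac Cr\|h\|_{\theta r}+CK\le\frac Cr\|u\|_{\theta r}+C\theta^{-n/2}K\le C\sqrt\theta\,N(r)+C\theta^{-n/2}K.
\]
Fixing $\theta$ small and using \eqref{eq:replace} again gives $N(r/8)\le\frac12N(r)+CK$. By iteration and doubling,
\begin{equation}\label{eq:zeros}
N(r)\le CK\qquad\mbox{for all }r\le1.
\end{equation}

\emph{Conclusion.} We have $\nabla u=0$ almost everywhere on $\{u=0\}$. Let $x\in\Om\cap B_{1/2}$ be at distance $s>0$ from this set. If $s\ge1/4$, apply the first estimate in \eqref{eq:harm} in $B_{1/4}(x)$. If $s<1/4$, apply it in $B_s(x)\subset B_{2s}(x_0)$, where $x_0$ is a nearest zero of $u$, and then use \eqref{eq:zeros}. In both cases, doubling gives the stated bound for $|\nabla u(x)|$.
\end{proof}

\section{Remarks on other lower bounds}

The proof of the first inequality in \eqref{eq:main} uses only Theorem \ref{thm:Kl}, so it holds on every closed, connected manifold of dimension $n-1\ge2$, diameter $D$, and Ricci curvature at least $n-2$. Applying it to shrinking subsets of the sphere gives a two-phase form of the Payne-Weinberger inequality: on a convex Euclidean domain of diameter $D$, the Rayleigh quotients of two disjointly supported functions satisfy $\sqrt{\la_+}+\sqrt{\la_-}\ge2\pi/D$.

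One can also measure $\Ga$ spectrally. Define $\beta\ge1$ so that $\beta(\beta+n-2)$ is the first non-zero Neumann eigenvalue of $W$. Then there is an absolute constant $c>0$ such that
\begin{equation}\label{eq:beta}
c\,(\beta-1)\le\inf\,(\alpha_++\alpha_--2)\le2(\beta-1),
\end{equation}
where the infimum is over admissible pairs on $\Ga$. The upper bound comes from the two parts of an eigenfunction. For the lower bound, the min-max principle gives $\beta\le\max(\alpha_+,\alpha_-)\le2+\delta$, which suffices if $\delta\ge1$. If $\delta\le1$, note that by separation of variables the spectral gap of $\gamma$ is $\min(\beta,2)$. So \eqref{eq:epsdelta} gives $\min(\beta,2)-1\le C\delta$, and \eqref{eq:beta} follows because $\beta\le3$.

We have not been able to answer the following two questions.

\medskip\noindent
1) Does \eqref{eq:beta} hold with $c=1$? That is, is it always true that $\alpha_++\alpha_-\ge1+\beta$?

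\medskip\noindent
2) What is the least $p>0$ such that $\alpha_+^p+\alpha_-^p\ge2$ in all dimensions? Corollary \ref{cor:sqrt} shows that $p\le1/2$. A formal second order expansion for Gaussian half-lines suggests the value $2\log2-1$.

\end{document}
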